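\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\Z}{\mathbb Z}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\OO}{\mathcal O}
\newcommand{\FF}{\mathbb F}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\od}{\operatorname{od}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\gtimes}{\mathbin{\hat\otimes}}
\newcommand{\Pf}{\noindent{\em Proof}. }
\newcommand{\EPf}{\hfill\qed\medskip}

\newtheorem{thm}{Theorem}[section]
\newtheorem{dfn}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ex}[thm]{Example}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\begin{document}
\title[A Thom Isomorphism for Infinite Tensor Products]{A Thom Isomorphism for Infinite Tensor Products and the $K$-Theory of Bernoulli Shifts}
\author{Claude}
\date{Autonomous unpublished manuscript}
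\subjclass{19K35, 46L80, 46L55}

\begin{abstract}
A $KK$-equivalence of nonzero unital $C^*$-algebras which preserves the class of the unit is shown to induce an equivariant $KK$-equivalence of their infinite tensor powers. This holds for every countable group and every permutation action on the tensor factors. The main ingredient is an infinite tensor product of Kasparov cycles, modelled on the infinite dimensional Bott-Dirac operator. Formulas for the $K$-theory of Bernoulli shifts and wreath products, previously derived from the Baum-Connes conjecture with coefficients, follow for all groups and for both the full and the reduced crossed product. We also show that the obstruction to the Baum-Connes conjecture is the $K$-theory of the crossed product of a Bernoulli shift on the Cuntz algebra $\OO_2$, and that for $H$ a-T-menable, $H\wr G$ satisfies the conjecture if and only if $G$ does. This applies to cocompact lattices $G$ in $SL_3(\mathbb R)$.
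\end{abstract}

\maketitle

\section{Introduction}

Let $V\to M$ be a complex vector bundle over a compact manifold. In Kasparov's language \cite{Kas88}, the Thom isomorphism theorem says that $C(M)$ and $C_0(V)$ are $KK$-equivalent. The same is true of the Cartesian powers $M^n$ and $V^n$, equivariantly for any group which permutes the $n$ factors.

Higson, Kasparov and Trout \cite{HKT98} extended the theorem to an infinite dimensional Euclidean space over a point, and Trout \cite{Tro03} extended it to Euclidean bundles of infinite rank. A notable feature of both results is that they need no amenability hypothesis on the group. In \cite{Tro03}, however, the base is a finite dimensional manifold and the action on it must have slices, over which the isomorphism is patched together. For an infinite Cartesian power $M^Z$ neither condition holds. The base is infinite dimensional, and the group acts on it by a Bernoulli shift.

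The natural setting for such powers is non-commutative. Let $G$ be a second countable, totally disconnected, locally compact group, e.g., a countable discrete group. Let $Z$ be a countable set on which $G$ acts with open stabilizers. A {\bf pointed $C^*$-algebra} $(A,p)$ is a separable $C^*$-algebra with a {\it nonzero} projection $p$. Its tensor power is the $G$-$C^*$-algebra
$$A^{\otimes Z}=\varinjlim_{S}\,A^{\otimes S}.$$
Here $S$ runs over the finite subsets of $Z$, the tensor products are minimal, and the connecting maps put $p$ in the new factors. The empty set gives an equivariant $*$-homomorphism $\iota:\C\to A^{\otimes Z}$. For unital $A$ we take $p=1$ unless we say otherwise. Thus $C(M)^{\otimes Z}=C(M^Z)$, and for countable groups $G$ and $H$,
$$C^*_r(H)^{\otimes Z}\rtimes_r G=C^*_r(H\wr_Z G),\qquad\text{where } H\wr_ZG=\Big(\bigoplus_Z H\Big)\rtimes G .$$
We write $H\wr G$ when $Z=G$. The analogue of the Thom isomorphism is the assertion that the equivariant $K$-theory of $A^{\otimes Z}$ depends only on the $KK$-class of $(A,p)$.

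The $K$-theory of these crossed products has been computed in increasing generality by Cuntz-Echterhoff-Li \cite{CEL13}, Flores-Pooya-Valette \cite{FPV17}, Li \cite{Li19} and Chakraborty-Echterhoff-Kranz-Nishikawa \cite{CEKN24}; see also Izumi \cite{Izu19} and Bunke \cite{Bun23}. The closest to the present paper is \cite{CEKN24}. The general method is to prove an equivalence for the finite subgroups of $G$, and then to pass to $G$ by {\it assuming the Baum-Connes conjecture with coefficients}.

This assumption is a serious restriction. The conjecture is false for some groups \cite{HLS02}, even without coefficients \cite{OAI26a,OAI26b}. With coefficients it is open for lattices in $SL_3(\mathbb R)$, where strong property (T) obstructs the known methods \cite{Laf10}. For the full crossed product, which is the one used in \cite{HKT98,Tro03}, property (T) already gives counterexamples. Moreover, Li and Miller \cite{LM26} have shown that the discretisation formula behind these computations can, in its general form, be equivalent to the conjecture.

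In this paper we show that for tensor powers no assumption on $G$ is needed. The method is suggested by the Bott-Dirac operator of \cite{HKT98,HK01}. That operator is an infinite sum of anticommuting copies of a one dimensional operator, and it acts on an infinite tensor product of Hilbert spaces formed along the Gaussian ground state. Now any Kasparov cycle which carries $[p]$ to $[q]$ can be adjusted so that its kernel is generated by one vector $\Omega$, and this vector can play the role of the Gaussian. An infinite tensor product changes to an inequivalent representation when $\Omega$ moves. It nevertheless varies as a continuous field, and this is all that a homotopy in $KK$-theory requires. Our main result is the following.

\begin{thm}\label{thm:main}
Let $(A,p)$ and $(B,q)$ be pointed $C^*$-algebras, and suppose that some $KK$-equivalence from $A$ to $B$ carries $[p]$ to $[q]$. Then, for every $G$ and $Z$, there is a $KK^G$-equivalence from $A^{\otimes Z}$ to $B^{\otimes Z}$ which is compatible with the maps $\iota$. If $\phi:A\to B$ is a $*$-homomorphism and a $KK$-equivalence, and $\phi(p)=q$, then $\phi^{\otimes Z}$ is such an equivalence.
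\end{thm}

From now on $\rtimes$ denotes either the full or the reduced crossed product, and $G_S$ is the setwise stabilizer of a finite set $S\subset Z$. The first consequence is the formula of \cite{Li19,CEKN24}, freed from its hypothesis on $G$.

\begin{thm}\label{thm:formula}
Suppose that some $KK$-equivalence from $A$ to $\C\oplus J$ carries $[p]$ to $[(1,0)]$. Then for every separable $G$-$C^*$-algebra $C$,
$$K_*\big((C\otimes A^{\otimes Z})\rtimes G\big)\cong K_*(C\rtimes G)\oplus\bigoplus_{S}K_*\big((C\otimes J^{\otimes S})\rtimes G_S\big),$$
where $S$ runs over representatives of the orbits of nonempty finite subsets of $Z$.
\end{thm}

The second consequence runs in the opposite direction, from Bernoulli shifts to the assembly map $\mu_C:K^{\rm top}_*(G;C)\to K_*(C\rtimes G)$.

\begin{thm}\label{thm:BC}
Suppose that the points of $Z$ have compact stabilizers, and let $C$ be a separable $G$-$C^*$-algebra.
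\begin{enumerate}
\item[(i)] For every pointed $C^*$-algebra $(A,p)$, the map $\mu_{C\otimes A^{\otimes Z}}$ is an isomorphism if and only if $\mu_C$ is.
\item[(ii)] Suppose also that every compact subgroup of $G$ fixes a point of $Z$. Then the projection onto $\C$ of the mapping cone of $\iota:\C\to\OO_2^{\otimes Z}$ is a Dirac morphism in the sense of Meyer and Nest \cite{MN06}. Hence there is an exact sequence
$$K^{\rm top}_*(G;C)\xrightarrow{\mu_C}K_*(C\rtimes G)\to K_*\big((C\otimes\OO_2^{\otimes Z})\rtimes G\big)\to K^{\rm top}_{*+1}(G;C)\xrightarrow{\mu_C}\cdots$$
\end{enumerate}
\end{thm}

A set $Z$ as in (ii) always exists: take the disjoint union of the $G/U$ over all compact open subgroups $U$. For a torsion-free discrete group we may take $Z=G$. Such a group therefore satisfies the Baum-Connes conjecture exactly when $\OO_2^{\otimes G}\rtimes_rG$ has zero $K$-theory.

\begin{cor}\label{cor:wreath}
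Let $G$ and $H$ be countable groups. Suppose either that $H$ is a-T-menable, or that $G$ is torsion-free and all the powers $H^n$ satisfy the Baum-Connes conjecture. Then $H\wr G$ satisfies the Baum-Connes conjecture if and only if $G$ does.
\end{cor}

Here the conjecture is the usual one, reduced and without coefficients. Lafforgue \cite{Laf02} proved it for cocompact lattices $\Gamma$ in $SL_3(\mathbb R)$ and $SL_3(\mathbb Q_p)$, so it holds for $\Z\wr\Gamma$. This group is not a-T-menable, since it contains $\Gamma$, and it does not have rapid decay \cite{Jol90}, since it contains $\Z\wr\Z$. In the same way, Theorem \ref{thm:BC} and \cite{Laf02} give the conjecture for $SL_n(\mathbb Q_p)$ with coefficients in any $A^{\otimes Z}$, where $Z$ is the vertex set of the building.

Our results are confined to tensor powers. They say nothing about general subshifts, and they leave open the conjecture with arbitrary coefficients for groups of higher rank.

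The paper is arranged as follows. Section 2 deals with one tensor factor and involves no group. In Section 3 we construct the equivariant Kasparov cycle of an infinite tensor product. Theorems \ref{thm:main} and \ref{thm:formula} are proved in Section 4, and Theorem \ref{thm:BC} and Corollary \ref{cor:wreath} in Section 5. Appendix A states the known results that we use.

\section{Pointed Kasparov Cycles: The Case of One Factor}

All $C^*$-algebras are separable, except for algebras $\LL(E)$ of adjointable operators, and all Hilbert modules are countably generated. The algebras $A$ and $B$ are trivially graded. We write $E=E_{\ev}\oplus E_{\od}$ for a graded module, and $\K(E)$ for its compact operators. A $*$-homomorphism of pointed $C^*$-algebras is {\bf pointed} if it preserves the given projections.

\begin{dfn}\label{def:cycle}
A {\bf pointed cycle} from $(A,p)$ to $(B,q)$ is a Kasparov $(A,B)$-cycle $(E,\pi,F)$ together with a vector $\Omega\in E_{\ev}$ such that
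\begin{enumerate}
\item[(i)] $\langle\Omega,\Omega\rangle=q$ and $\pi(p)\Omega=\Omega$;
\item[(ii)] $F$ is self-adjoint and commutes with $\pi(p)$;
\item[(iii)] $F^2=1-P$, where $Pv=\Omega\langle\Omega,v\rangle$.
\end{enumerate}
\end{dfn}

Then $\Omega q=\Omega$, and $P$ is a compact projection with range $\Omega B\cong qB$ which commutes with $\pi(p)$. The operator $F$ vanishes on $PE$ and is a self-adjoint unitary on $E'=(1-P)E$. In particular, the class of the cycle carries $[p]$ to $[q]$.

\medskip
\noindent{\bf Important Note:} Nothing is required of $\pi(a)\Omega$ for $a\neq p$. This is why pointed cycles are plentiful.
\medskip

A pointed cycle $\xi$ can be pulled back along a pointed $*$-homomorphism $\phi:A'\to A$. It can also be pushed forward along a pointed $*$-homomorphism $\chi:(B,q)\to(B',q')$, using the module $E\otimes_BB'$ and the vector $\Omega\otimes q'$. We denote the results by $\phi^*\xi$ and $\chi_*\xi$. A {\bf homotopy} is a pointed cycle from $(A,p)$ to $(B[0,1],q)$, where $B[0,1]=C([0,1],B)$. We write $\sim$ for the equivalence relation generated by homotopy and unitary equivalence.

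\begin{ex}
The {\bf identity cycle} $1_A$ has $E_{\ev}=A$, $E_{\od}=(1-p)A$, $\pi(a)=a\oplus0$ and $\Omega=p$. The operator $F$ is zero on $pA$ and exchanges the two copies of $(1-p)A$.
\end{ex}

We call a Kasparov cycle {\bf degenerate} if its operator is a self-adjoint unitary which commutes with the representation. If $\xi$ is pointed and $\delta$ is degenerate, then $\xi\oplus\delta$ is pointed and
\begin{equation}\label{eq:degenerate}
\xi\oplus\delta\sim\xi .
\end{equation}
A homotopy is given by $C([0,1],E_\xi)\oplus C_0([0,1),E_\delta)$.

Because $p\neq0$, there is a representation $\sigma$ of $A$ on a separable Hilbert space $\mathcal H$, of infinite multiplicity, with $\sigma(p)\ne0$. Any such $\sigma$ gives a {\bf standard degenerate cycle} $\delta$, consisting of two copies of $\mathcal H\otimes B$ and the operator which exchanges them. Note that $\sigma(p)\mathcal H\otimes B\cong\ell^2(B)$ and $\delta\oplus\delta\cong\delta$.

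\begin{dfn}
Let $\eta=(E,\pi,F)$ be a Kasparov $(A,B)$-cycle, and put $e=\pi(p)$. We call $\eta$ {\bf normalized} if $F$ is a self-adjoint contraction which commutes with $e$, and $F^2=1$ on $(1-e)E$. A {\bf pointing} of a normalized cycle is a unitary
$$U:eE_{\ev}\to qB\oplus eE_{\od}$$
which differs from the map $v\mapsto(0,Fv)$ by a compact operator.
\end{dfn}

A pointing turns $\eta$ into a pointed cycle $\eta_U$ with the same class in $KK(A,B)$. Namely, put $\Omega=U^*(q,0)$, and replace $F$ on $eE$ by the odd self-adjoint operator whose restriction to $eE_{\ev}$ is the second component of $U$. Every pointed cycle arises in this way, from the pointing $v\mapsto(\langle\Omega,v\rangle,Fv)$. If $U$ is one pointing of $\eta$, then the others are the operators $Uw$ with $w$ a unitary in $1+\K(eE_{\ev})$. A norm continuous path of pointings gives a homotopy.

\begin{lem}\label{lem:normalize}
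Every Kasparov $(A,B)$-cycle can be replaced by a normalized one with the same class. The replacement commutes with pushforward, and to a cycle which is already normalized it only adds a degenerate cycle with the zero representation.
\end{lem}

\Pf Take the self-adjoint part of $eFe+(1-e)F(1-e)$, and apply to it the function $x\mapsto\max(-1,\min(1,x))$. This gives a self-adjoint contraction $F_1$ which commutes with $e$ and defines the same class \cite[17.4]{Bla98}. Now add a second copy of $(1-e)E$, with the opposite grading and the zero representation. On the two copies use the operator
$$\begin{pmatrix}F_1&(1-F_1^2)^{1/2}\\(1-F_1^2)^{1/2}&-F_1\end{pmatrix}.$$
The last two assertions can be read off from these formulas. \EPf

\begin{lem}\label{lem:exist}
Let $\eta$ be a normalized cycle whose class carries $[p]$ to $[q]$, and let $\delta$ be a standard degenerate cycle. Then $\eta\oplus\delta$ has a pointing.
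\end{lem}

\Pf For the cycle $\eta\oplus\delta$, the modules $eE_{\ev}$ and $qB\oplus eE_{\od}$ are both isomorphic to $\ell^2(B)$, by (H1) of the Appendix. The map $v\mapsto(0,Fv)$ between them is unitary modulo compact operators, and its index is $[q]-[q]=0$. By (H2) it becomes a compact perturbation of a unitary when finitely many more copies of $\delta$ are added. These copies are absorbed by $\delta$. \EPf

\begin{lem}\label{lem:lift}
Let $\xi$ be a pointed cycle and $\eta$ a normalized cycle with the same class in $KK(A,B)$. Let $\delta$ be any standard degenerate cycle. Then $\eta\oplus\delta$ has a pointing $U$ such that $(\eta\oplus\delta)_U\sim\xi$.
\end{lem}

\Pf Choose a Kasparov $(A,B[0,1])$-cycle with endpoints $\xi$ and $\eta$. Normalize it and add the constant cycle $\delta$. We obtain a normalized cycle $\zeta$ with endpoints $\xi\oplus\epsilon_0\oplus\delta$ and $\eta\oplus\epsilon_1\oplus\delta$, where the $\epsilon_i$ are degenerate and have the zero representation. The class of $\zeta$ carries $[p]$ to $[q]$, since this is true at the endpoint $0$. By Lemma \ref{lem:exist}, $\zeta$ has a pointing $(U_t)_{t\in[0,1]}$.

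The pointed cycle $\xi\oplus\epsilon_0\oplus\delta$ has its own pointing, which equals $U_0w$ for a unitary $w$ with $w-1$ compact. The module $eE_{\ev}$ of $\zeta$ is isomorphic to $C([0,1],\ell^2(B))$, so we may regard $w$ as a constant function. Then $(U_tw)$ is a pointing of $\zeta$. It gives a homotopy from $\xi\oplus\epsilon_0\oplus\delta$ to $(\eta\oplus\delta)_{U_1w}\oplus\epsilon_1$. Now apply (\ref{eq:degenerate}). \EPf

We can now invert a $KK$-equivalence by pointed cycles.

\begin{thm}\label{thm:inverse}
Let $\phi:(A,p)\to(B,q)$ be a pointed $*$-homomorphism which is a $KK$-equivalence. There are pointed cycles $\xi$ and $\xi'$ from $(B,q)$ to $(A,p)$ such that
$$\phi^*\xi\sim1_A\qquad\text{and}\qquad\phi_*\xi'\sim1_B .$$
\end{thm}

\Pf Let $\eta_0$ be a normalized $(B,A)$-cycle which represents the inverse of $\phi$. Let $\delta$ be a standard degenerate $(B,A)$-cycle, and put $\eta=\eta_0\oplus\delta=(E,\pi,F)$ and $e=\pi(q)$.

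The cycle $\phi^*\eta_0$ is normalized and represents the identity of $A$, and $\phi^*\delta$ is a standard degenerate cycle. By Lemma \ref{lem:lift}, $\phi^*\eta$ has a pointing $U$ with $(\phi^*\eta)_U\sim1_A$. Since $\pi(\phi(p))=e$, the unitary $U$ is also a pointing of $\eta$. Take $\xi=\eta_U$.

The cycle $\phi_*\eta$ is normalized and represents the identity of $B$. Let $\delta'$ be a standard degenerate $(B,B)$-cycle. By Lemma \ref{lem:lift} there is a pointing $V$ with $(\phi_*\eta\oplus\delta')_V\sim1_B$. A second pointing of the same cycle is $(U\otimes1)\oplus1$. Hence
$$V=\big((U\otimes1)\oplus1\big)\,w$$
for a unitary $w\in1+\K(N)$, where $N=(eE_{\ev}\otimes_AB)\oplus\ell^2(B)$.

We have $eE_{\ev}\cong\ell^2(A)$ and $N\cong\ell^2(B)$. The $*$-homomorphism $\K(eE_{\ev})\to\K(N)$, $T\mapsto(T\otimes1)\oplus0$, induces $\phi_*:K_1(A)\to K_1(B)$, which is surjective. By (H3) there is a unitary $v\in1+\K(eE_{\ev})$ such that $(v\otimes1)\oplus1$ is joined to $w$ by a path of unitaries in $1+\K(N)$. So $V$ is joined to $(Uv\otimes1)\oplus1$ by a path of pointings, and
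$$1_B\sim\phi_*(\eta_{Uv})\oplus\delta'\sim\phi_*(\eta_{Uv}).$$
Take $\xi'=\eta_{Uv}$. \EPf

The next result reduces a general $KK$-equivalence to $*$-homomorphisms. It will spare us from computing any Kasparov products of infinite tensor powers.

\begin{prop}\label{prop:zigzag}
Suppose that $x\in KK(A,B)$ is invertible and carries $[p]$ to $[q]$. Then there are pointed $*$-homomorphisms
$$(A,p)\longrightarrow(D,e)\longleftarrow(B,q)$$
which are both $KK$-equivalences.
\end{prop}

\Pf By Lemmas \ref{lem:normalize} and \ref{lem:exist}, $x$ is represented by a pointed cycle. To this cycle, and also to $1_B$, add degenerate cycles so that $eE_{\od}$ and $(1-e)E_{\od}$ both become isomorphic to $\ell^2(B)$. Here $e$ is the image of $p$, respectively $q$. Since $E_{\ev}=\Omega B\oplus FE_{\od}$, the two quadruples $(E,F,\Omega,e)$ are then isomorphic, and we identify them. We now have representations $\pi$ of $A$ and $\pi'$ of $B$ on the same module, with $\pi(p)=e=\pi'(q)$.

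By Lemma \ref{lem:swindle} there is a separable $KK$-contractible subalgebra $R\subset\LL(E_{\od})$ which contains the restrictions of $\pi(A)$ and $\pi'(B)$ to $E_{\od}$. Put
$$D=\{\,T=T_{\ev}\oplus T_{\od}\in\LL(E):\ T_{\od}\in R,\ [F,T]\in\K(E)\,\}.$$
There is an exact sequence $0\to\K(E_{\ev})\to D\to R\to0$, which is split by $T\mapsto FTF\oplus T$. So the inclusion of $\K(E_{\ev})$ in $D$ is a $KK$-equivalence.

The pair $(E,F)$ defines a class $c\in KK(D,B)$. Its restriction to $\K(E_{\ev})$ is the Morita equivalence given by $E_{\ev}\cong\ell^2(B)$, so $c$ is invertible. Finally, $\pi$ and $\pi'$ map into $D$, and $[\pi]\otimes_Dc=x$ and $[\pi']\otimes_Dc=1$. Hence both are $KK$-equivalences. \EPf

\section{The Kasparov Cycle of an Infinite Tensor Product}

Fix a pointed cycle $\xi=(E,\pi,F,\Omega)$ from $(A,p)$ to $(B,q)$. In this section we construct a class
$$\xi^{\otimes Z}\in KK^G(A^{\otimes Z},B^{\otimes Z}).$$

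For a finite set $S\subset Z$, let $E^{\otimes S}$ be the graded exterior tensor product of copies of $E$ indexed by $S$. It is a Hilbert $B^{\otimes S}$-module. Different orderings of $S$ are identified by the Koszul sign rule. For $S\subset T$, putting $\Omega$ in the new factors gives a map $E^{\otimes S}\to E^{\otimes T}$. Since $\langle\Omega,\Omega\rangle=q$, this map is compatible with the inner products and with $B^{\otimes S}\to B^{\otimes T}$.

\begin{dfn}
For $Y\subset Z$, let $E^{\otimes Y}$ be the direct limit of the modules $E^{\otimes S}$ over the finite subsets $S\subset Y$. It is a graded Hilbert $B^{\otimes Y}$-module.
\end{dfn}

The group $G$ acts continuously on $E^{\otimes Z}$ by permuting the factors. Since $\pi(p)\Omega=\Omega$, the projections $\pi(p)^{\otimes S}$ define a projection $\pi(p)^{\otimes Y}$ on $E^{\otimes Y}$. We let $a\in A^{\otimes S}$ act on $E^{\otimes Z}=E^{\otimes S}\gtimes E^{\otimes Z\setminus S}$ by
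\begin{equation}\label{eq:rep}
\pi^{\otimes S}(a)\gtimes\pi(p)^{\otimes Z\setminus S}.
\end{equation}
This defines an equivariant representation $\pi^{\otimes Z}$ of $A^{\otimes Z}$.

The decomposition $E=PE\oplus E'$ gives
$$E^{\otimes Z}=\bigoplus_{S\text{ finite}}E_S,\qquad E_S=(E')^{\otimes S}\gtimes(PE)^{\otimes Z\setminus S}.$$
The identity operator of $(PE)^{\otimes Z\setminus S}$ is compact, being the rank one projection of the vector $\Omega^{\otimes Z\setminus S}$. For $z\in S$, let $F_z$ denote $F$ acting in the factor $z$ of $E_S$. These operators are anticommuting self-adjoint unitaries.

Our operator will be a combination of the $F_z$. To choose the coefficients we need two devices. The first is the familiar passage to an unbounded cycle, due to Baaj and Julg \cite{BJ83}. Put $\Sigma=\{0\}\cup[1,\infty)$.

\begin{dfn}\label{def:scale}
A {\bf scale} $h$ for $\xi$ is a nondegenerate $*$-homomorphism $C_0(\Sigma)\to\K(E)$, written $f\mapsto f(h)$, such that
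\begin{enumerate}
\item[(i)] the characteristic function of $\{0\}$ is sent to $P$;
\item[(ii)] each $f(h)$ is even and commutes with $F$ and $\pi(p)$;
\item[(iii)] $\|[f(h/r),\pi(a)]\|\to0$ as $r\to\infty$, for all $f\in C_0[0,\infty)$ and $a\in A$.
\end{enumerate}
\end{dfn}

We think of $h$ as an unbounded operator which is $0$ on $PE$ and at least $1$ on $E'$. Only bounded continuous functions of it will occur.

\begin{lem}\label{lem:scale}
Let $k\in\K(E')$ be an even, strictly positive contraction which commutes with $F$ and $\pi(p)$. There is a proper continuous function $\psi:(0,1]\to[1,\infty)$ such that $h=0\oplus\psi(k)$ is a scale. In particular, scales exist.
\end{lem}

\Pf Let $a_1,a_2,\dots$ be dense in $A$. By (H4) we can choose functions $\chi_n\in C_c(0,1]$, with $0\le\chi_n\le1$ and $\chi_n=1$ on $[1/n,1]$, such that $u_n=P+\chi_n(k)$ satisfies
$$\|[u_n,\pi(a_j)]\|\le2^{-n}\qquad(j\le n).$$
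Put $\psi=1+\sum_n(1-\chi_n)$. The sum is locally finite on $(0,1]$ and tends to infinity at $0$. Conditions (i) and (ii) are clear.

The bounded operators $h_m=(1-P)+\sum_{n\le m}(1-u_n)$ satisfy $\|[h_m,\pi(a_j)]\|\le c_j$, with $c_j$ independent of $m$. By Dini's theorem, $(1+h_m/r)^{-1}$ converges in norm to $(1+h/r)^{-1}$. Hence
$$\|[(1+h/r)^{-1},\pi(a_j)]\|\le c_j/r .$$
Since $(1+x)^{-1}$ generates $C_0[0,\infty)$, this proves (iii).

To obtain an element $k$, average any strictly positive contraction in $\K(E')$ over conjugation by the finite group generated by $F$, $2\pi(p)-1$ and the grading operator. \EPf

The second device is a weight on the set of factors. It is adapted from the perturbation which Higson and Kasparov \cite{HK01} use to give the Bott-Dirac operator a compact resolvent.

\begin{lem}\label{lem:weight}
There is a function $\alpha:Z\to\{1,2,\dots\}$ such that each set $Z_n=\{z:\alpha(z)\le n\}$ is finite, $\alpha$ is fixed by an open subgroup of $G$, and $\alpha\circ g-\alpha$ is bounded for each $g\in G$.
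\end{lem}

\Pf Let $U$ be a compact open subgroup, and let $K_1\subset K_2\subset\cdots$ be compact symmetric sets which cover $G$. Since stabilizers are open, a compact set moves a finite set into a finite set. So we can choose finite $U$-invariant sets $Z_1\subset Z_2\subset\cdots$, with union $Z$, such that $K_nZ_n\subset Z_{n+1}$. Let $\alpha(z)$ be the least $n$ with $z\in Z_n$. If $g\in K_m$, then $\alpha(g^{\pm1}z)\le\max(\alpha(z),m)+1\le\alpha(z)+m$. \EPf

Fix $\alpha$ once and for all, and let $h$ be a scale. Consider the locally compact space
$$X=\coprod_{S\text{ finite}}[1,\infty)^S ,$$
with coordinates $h_z$ $(z\in S)$ on the component $[1,\infty)^S$. Let a function on this component act on $E_S$ through the tensor product of the scales. We obtain a nondegenerate $*$-homomorphism
\begin{equation}\label{eq:compact}
C_0(X)\to\K(E^{\otimes Z}),
\end{equation}
which extends to $C_b(X)$. Its image commutes with the operators $F_z$. On the component $[1,\infty)^S$ put
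$$\lambda_z=h_z+\alpha(z),\qquad\rho=\Big(\sum_{z\in S}\lambda_z^2\Big)^{1/2}.$$
The function $\rho:X\to\Sigma$ is proper, because the set $\{\rho\le n\}$ meets only the components with $S\subset Z_n$.

\begin{dfn}
Let $\FF$ be the operator on $E^{\otimes Z}$ which is zero on $E_\emptyset$ and is given on the other summands $E_S$ by
$$\FF=\sum_{z\in S}\frac{\lambda_z}{\rho}\,F_z .$$
For $Y\subset Z$, define $\rho_Y$ and $\FF_Y$ on $E^{\otimes Y}$ in the same way.
\end{dfn}

If $c_z$ are bounded continuous real functions on $[1,\infty)^S$, then
\begin{equation}\label{eq:clifford}
\Big(\sum_{z\in S}c_zF_z\Big)^2=\sum_{z\in S}c_z^2 .
\end{equation}
Hence $\FF$ is an odd self-adjoint contraction, and $1-\FF^2$ is the compact projection onto $E_\emptyset$.

\begin{thm}\label{thm:cycle}
The triple $(E^{\otimes Z},\pi^{\otimes Z},\FF)$ is a $G$-equivariant Kasparov cycle.
\end{thm}

\Pf We first show that $g(\FF)-\FF$ is compact. The operator $g(\FF)$ is given by the same formula as $\FF$, with $\alpha\circ g^{-1}$ in place of $\alpha$. Denote the corresponding functions by $\lambda'_z$ and $\rho'$, and let $c$ be a bound for $|\alpha\circ g^{-1}-\alpha|$. By (\ref{eq:clifford}), $(g(\FF)-\FF)^2$ is given by the function
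$$\sum_{z\in S}\Big(\frac{\lambda'_z}{\rho'}-\frac{\lambda_z}{\rho}\Big)^2\ \le\ \frac4{\rho^2}\sum_{z\in S}(\lambda'_z-\lambda_z)^2\ \le\ \frac{4c^2|S|}{\rho^2}.$$
For every $n$ we have $|S|\le|Z_n|+\rho^2/n^2$. Since $\rho$ is proper, the function therefore lies in $C_0(X)$. By (\ref{eq:compact}), the self-adjoint operator $g(\FF)-\FF$ has compact square, and so is compact. The map $g\mapsto g(\FF)$ is locally constant by Lemma \ref{lem:weight}.

It remains to consider commutators. For an elementary tensor $a$, the operator (\ref{eq:rep}) is the product of $1\gtimes\pi(p)^{\otimes Z\setminus S}$, which commutes with $\FF$, and finitely many operators which each act in one factor. So fix $w\in Z$, put $Y=Z\setminus\{w\}$, and write $E^{\otimes Z}=E\gtimes E^{\otimes Y}$. It suffices to show that $[\FF,\pi(a)\gtimes1]$ is compact for $a\in A$.

On $E$ put $\lambda=h+\alpha(w)(1-P)$. Define bounded norm continuous functions $u,v:\Sigma\to\LL(E)$ by $u(0)=F$, $v(0)=0$ and
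$$u(r)=F\,\frac{\lambda}{(\lambda^2+r^2)^{1/2}},\qquad v(r)=\frac{r}{(\lambda^2+r^2)^{1/2}}\qquad(r\ge1).$$
Such functions act on $E\gtimes E^{\otimes Y}$ when $\rho_Y$ is substituted for $r$. Checking on each summand $E_S$, we find
$$\FF=u(\rho_Y)+v(\rho_Y)\,(1\gtimes\FF_Y).$$
The operator $1\gtimes\FF_Y$ commutes with $\pi(a)\gtimes1$. Since $\rho_Y$ is proper, the elements of $C_0(\Sigma,\K(E))$ act as compact operators. So it suffices to show that the functions $[u(r),\pi(a)]$ and $[v(r),\pi(a)]$ belong to $C_0(\Sigma,\K(E))$.

Their values are compact, because $u(r)-F$, $v(r)$ and $[F,\pi(a)]$ are compact. As $r\to\infty$ we may replace $\lambda$ by $h$, at the cost of an error of norm at most $\alpha(w)/r$. Then $[v(r),\pi(a)]\to0$ by Definition \ref{def:scale}(iii). For $u$, put $f(x)=x(1+x^2)^{-1/2}$ and write
$$[Ff(h/r),\pi(a)]=[F,\pi(a)]\,f(h/r)+F\,[f(h/r),\pi(a)].$$
The first term tends to zero because $[F,\pi(a)]$ is compact and $f(h/r)\to0$ strictly. The second tends to zero by Definition \ref{def:scale}(iii), applied to $1-f$. \EPf

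\begin{thm}\label{thm:power}
The class $\xi^{\otimes Z}\in KK^G(A^{\otimes Z},B^{\otimes Z})$ of this cycle does not depend on the scale. Moreover:
\begin{enumerate}
\item[(i)] $(\phi^*\xi)^{\otimes Z}=(\phi^{\otimes Z})^*(\xi^{\otimes Z})$ and $(\chi_*\xi)^{\otimes Z}=(\chi^{\otimes Z})_*(\xi^{\otimes Z})$ for pointed $*$-homomorphisms $\phi$ and $\chi$;
\item[(ii)] if $\xi_0\sim\xi_1$, then $\xi_0^{\otimes Z}=\xi_1^{\otimes Z}$;
\item[(iii)] $(1_A)^{\otimes Z}$ is the identity of $A^{\otimes Z}$.
\end{enumerate}
\end{thm}

\Pf Write $[\xi,h]$ for the class defined by the scale $h$. This is also a scale for $\phi^*\xi$, and $h\otimes1$ is a scale for $\chi_*\xi$. With these choices, (i) holds at the level of cycles. For the pushforward, use the isomorphism
$$E^{\otimes Z}\otimes_{B^{\otimes Z}}(B')^{\otimes Z}\cong(E\otimes_BB')^{\otimes Z},$$
which is the limit of the corresponding isomorphisms for finite sets.

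Now let $\zeta$ be a homotopy with a scale $h$, and let $\chi_t:B[0,1]\to B$ be evaluation at $t$. The equivariant $*$-homomorphisms $\chi_t^{\otimes Z}$ are continuous in $t$ on each elementary tensor, so they form a homotopy. Therefore
\begin{equation}\label{eq:ends}
[\chi_{0*}\zeta,h\otimes1]=[\chi_{1*}\zeta,h\otimes1].
\end{equation}

Next let $h$ and $h'$ be two scales for $\xi$, and suppose first that $h'$ is a continuous function of $h$. The corresponding operators $\FF$ and $\FF'$ both have the form $\sum c_zF_z$, where $c_z\ge0$ are functions on the same space $X$ and $\sum c_z^2=1$. By (\ref{eq:clifford}), the square of $(1-t)\FF+t\FF'$ is at least $1/2$ on the complement of $E_\emptyset$. The signs of these operators form an operator homotopy of equivariant Kasparov cycles. Hence $[\xi,h]=[\xi,h']$.

For two arbitrary scales, let $k_0,k_1\in\K(E')$ be their inverses on $E'$. The function $k_t=(1-t)k_0+tk_1$ is a strictly positive element of $C([0,1],\K(E'))$. By Lemma \ref{lem:scale}, some $0\oplus\psi(k_t)$ is a scale for the constant homotopy. Its endpoints are functions of $h$ and of $h'$. So (\ref{eq:ends}) and the previous paragraph give $[\xi,h]=[\xi,h']$. This proves independence of the scale, and with it (i) and (ii).

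For the identity cycle, $\pi^{\otimes Z}$ acts by left multiplication on the invariant summand $(E_{\ev})^{\otimes Z}=A^{\otimes Z}$, and by zero on its complement. It acts by compact operators, so $\FF$ may be replaced by $0$. This proves (iii). \EPf

\section{Proof of the Isomorphism Theorem \ref{thm:main}}

\noindent{\em Proof of Theorem \ref{thm:main}}. Suppose first that $\phi:(A,p)\to(B,q)$ is a pointed $*$-homomorphism and a $KK$-equivalence. Let $\xi$ and $\xi'$ be as in Theorem \ref{thm:inverse}. By Theorem \ref{thm:power},
$$[\phi^{\otimes Z}]\otimes_{B^{\otimes Z}}\xi^{\otimes Z}=(\phi^*\xi)^{\otimes Z}=1,\qquad
(\xi')^{\otimes Z}\otimes_{A^{\otimes Z}}[\phi^{\otimes Z}]=(\phi_*\xi')^{\otimes Z}=1 .$$
Thus $[\phi^{\otimes Z}]$ has an inverse on each side, and so is invertible. Also $\phi^{\otimes Z}\circ\iota=\iota$.

In general, apply this to the two $*$-homomorphisms of Proposition \ref{prop:zigzag}. They give $KK^G$-equivalences $A^{\otimes Z}\to D^{\otimes Z}\leftarrow B^{\otimes Z}$, both compatible with $\iota$. \EPf

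If $A$ and $B$ satisfy the universal coefficient theorem \cite{RS87}, the hypothesis just says that there is an isomorphism $K_*(A)\cong K_*(B)$ of graded groups which carries $[p]$ to $[q]$.

\begin{ex}
Let $V\to M$ be a complex vector bundle of positive rank over a nonempty compact manifold, and let $W$ be its fiberwise one point compactification. The classical Thom isomorphism gives $K^*(W)\cong K^*(M)\oplus K^*(M)$, with the unit corresponding to $(1,0)$. Composing with $(x,y)\mapsto(x,x+y)$, we see that $C(W^Z)$ is $KK^G$-equivalent to $C(M^Z\times\{0,1\}^Z)$. This is a Thom isomorphism over the infinite dimensional base $M^Z$.
\end{ex}

\begin{ex}
The unital inclusion $\C\to\OO_\infty^{\otimes Z}$ is a $KK^G$-equivalence for every $G$ and $Z$.
\end{ex}

\noindent{\em Proof of Theorem \ref{thm:formula}}. For a finite set $T$ we have $(\C\oplus J)^{\otimes T}=\bigoplus_{S\subset T}J^{\otimes S}$. The connecting maps defined by the projection $(1,0)$ are the inclusions of summands. So Theorem \ref{thm:main} gives a $KK^G$-equivalence
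\begin{equation}\label{eq:sum}
A^{\otimes Z}\ \simeq\bigoplus_{S\subset Z\text{ finite}}J^{\otimes S}.
\end{equation}
(The algebra on the right is the one used in \cite{CEKN24}.) The sum over the orbit of $S$ is $\Ind_{G_S}^GJ^{\otimes S}$. Now tensor with $C$, and apply Kasparov's descent and Green's imprimitivity theorem. \EPf

An algebra $J$ as in Theorem \ref{thm:formula} exists whenever $[p]\in KK(\C,A)$ has a left inverse, for instance when $A$ has a character which is nonzero on $p$. The next result removes the Baum-Connes hypothesis from the theorem of Li \cite{Li19}.

\begin{cor}\label{cor:lamp}
Let $G$ be a countable group and $H$ a finite group. Let $\Lambda$ be the set of functions from $Z$ to the unitary dual of $H$ whose value is the trivial representation at all but finitely many points. Then
$$K_*(C^*_r(H\wr_ZG))\cong\bigoplus_{[f]\in G\backslash\Lambda}K_*(C^*_r(G_f)),$$
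where $G_f$ is the stabilizer of $f$. The same formula holds for the full group $C^*$-algebras.
\end{cor}

\Pf The algebra $C^*(H)$ is finite dimensional, and one of its summands is $\C$. So the class of its unit is part of a basis of $K_0$. We may therefore take $J=\C^k$, where $k$ is the number of nontrivial irreducible representations of $H$. The right side of (\ref{eq:sum}) is then $C_0(\Lambda)$. \EPf

\section{Bernoulli Shifts and the Baum-Connes Conjecture}

When $[p]$ has no left inverse, as for $M_2(\C)$ or $\OO_2$, the direct sum (\ref{eq:sum}) must be replaced by a filtration. Filtrations of finite tensor powers of this kind appear in \cite{Izu19,CEKN24}. Here we need one for the infinite power, with equivariant completely positive sections. We use the triangulated structure of $KK^G$, which is recalled in the Appendix.

\begin{thm}\label{thm:filtration}
Let $(A,p)$ be a pointed $C^*$-algebra, and let $Q$ be the third object of an exact triangle on $[p]\in KK(\C,A)$. Then the mapping cone of $\iota:\C\to A^{\otimes Z}$ belongs to the localizing subcategory $\mathcal T$ of $KK^G$ generated by the algebras $\Ind_{G_S}^GQ^{\otimes S}$, for $S\subset Z$ finite and nonempty.
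\end{thm}

\Pf Let $\K=\K(\ell^2\N)$, with matrix units $e_{ij}$, $i,j\ge0$. The triangle determines a class in $KK^1(Q,\C)$. Represent it by an extension
$$0\to\K\to D\to Q\to0$$
with a completely positive contractive section $\sigma$. Comparing the two triangles gives a $KK$-equivalence from $D$ to $A$ which carries $[e_{00}]$ to $[p]$. By Theorem \ref{thm:main}, we may replace $(A,p)$ by $(D,e_{00})$.

For finite $S$, let $D_S$ be the ideal $D^{\otimes S}\otimes\K^{\otimes Z\setminus S}$ of $D^{\otimes Z}$. Let $I_k$ be the closed span of the $D_S$ with $|S|\le k$. These are increasing $G$-invariant ideals with dense union. For $Y\subset Z$, the algebra $\K^{\otimes Y}$ consists of the compact operators on a Hilbert space whose basis is indexed by the finitely supported functions $m:Y\to\N$. Write $e_{mn}$ for its matrix units. In particular, $\iota$ is the inclusion in $I_0=\K^{\otimes Z}$ of the projection onto an invariant vector, so $\C\to I_0$ is a $KK^G$-equivalence.

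We claim that for $k\ge1$ there is an exact sequence
\begin{equation}\label{eq:layer}
0\to I_{k-1}\to I_k\to\bigoplus_{|S|=k}Q^{\otimes S}\otimes\K^{\otimes Z\setminus S}\to0 .
\end{equation}
Indeed, let $|S|=k$. The quotient map $D^{\otimes Z}\to Q^{\otimes S}\otimes D^{\otimes Z\setminus S}$ kills $D_T$ unless $S\subset T$. It maps $D_S$ onto $Q^{\otimes S}\otimes\K^{\otimes Z\setminus S}$. Its kernel in $D_S$ is $\sum_{z\in S}D_{S\setminus\{z\}}\subset I_{k-1}$, because a semisplit extension stays exact under minimal tensor products. Since $D_SD_T\subset D_{S\cap T}$, the images of the various $D_S$ in $I_k/I_{k-1}$ are orthogonal. This proves the claim.

Next we construct an equivariant completely positive contractive section for (\ref{eq:layer}). In the unitization of $D$, put $c_j=1-e_{00}-\dots-e_{jj}$. For a finitely supported function $m$, let $|m|$ be its largest value (zero if its domain is empty). Then
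$$c_S=\sum_{m:Z\setminus S\to\N}c_{|m|}^{\otimes S}\otimes e_{mm}$$
is a projection in the multiplier algebra of $D_S$. Since each $c_j$ maps to $1$ in the unitization of $Q$, the map
$$s_S(x)=c_S\,(\s\!igma^{\otimes S}\otimes\id)(x)\,c_S$$
is a completely positive contractive section over the summand $S$ of (\ref{eq:layer}).

The ranges of $s_S$ and $s_T$ are orthogonal when $S\ne T$ and $|S|=|T|$. To see this, choose $z\in S\setminus T$ and $z'\in T\setminus S$, and suppose that
$$(c_{|m|}^{\otimes S}\otimes e_{mm})(c_{|n|}^{\otimes T}\otimes e_{nn})\neq0 .$$
The factor at $z$ forces $n(z)>|m|$, and the factor at $z'$ forces $m(z')>|n|$. Hence $|n|>|m|>|n|$, which is impossible. So the sum of the maps $s_S$ is again a completely positive contraction. It is equivariant, since its definition involves no choice of points of $Z$.

Thus (\ref{eq:layer}) gives an exact triangle in $KK^G$. Its quotient is equivariantly Morita equivalent to $\bigoplus_{|S|=k}Q^{\otimes S}$, which belongs to $\mathcal T$.

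Finally, we pass to the limit. Put
$$r_k=\sum_{|S|\le k}c_0^{\otimes S}\otimes e_{00}^{\otimes Z\setminus S}.$$
On an element $x\in D^{\otimes T}$, with $T$ finite, only the terms with $S\subset T$ act. It follows that $r_k$ is an invariant projection in the multiplier algebra of $D^{\otimes Z}$, that $r_kxr_k\in I_k$, and that $r_kxr_k=x$ for $k\ge|T|$. By (T2), $D^{\otimes Z}$ is the homotopy colimit of the $I_k$.

The Verdier quotient functor $KK^G\to KK^G/\mathcal T$ preserves countable direct sums \cite{Nee01}, and hence homotopy colimits. It inverts every map $I_{k-1}\to I_k$. Therefore it inverts $I_0\to D^{\otimes Z}$, and so also $\iota$. This means that the cone of $\iota$ lies in $\mathcal T$. \EPf

\noindent{\em Proof of Theorem \ref{thm:BC}}. The groups $G_S$ with $S\ne\emptyset$ are compact. By Theorem \ref{thm:filtration}, the mapping cone $C_\iota$ of $\iota$ belongs to $\langle\mathcal{CI}\rangle$. By (T3), so does $C\otimes C_\iota$, and its assembly map is an isomorphism. Part (i) follows from the mapping cone exact sequences and the Five Lemma.

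For (ii), let $L$ be a compact subgroup, and let $z$ be a point which it fixes. As an $L$-$C^*$-algebra,
$$\OO_2^{\otimes Z}=\OO_2\otimes\OO_2^{\otimes Z\setminus\{z\}},$$
with the trivial action on the first factor. Since $\OO_2$ is $KK$-contractible, $\OO_2^{\otimes Z}$ is zero in $KK^L$. So $C_\iota\to\C$ is a $KK^L$-equivalence for every compact $L$. Since $C_\iota\in\langle\mathcal{CI}\rangle$, this map is a Dirac morphism. The exact sequence is the mapping cone sequence, combined with (T4). \EPf

\noindent{\bf Important Note:} The requirement that the projections be nonzero, which we used to form standard degenerate cycles, cannot be dropped from Theorem \ref{thm:main}. Otherwise $\OO_2^{\otimes Z}$ would be $KK^G$-equivalent to the zero algebra. By Theorem \ref{thm:BC}(ii), every countable group would then satisfy the Baum-Connes conjecture with coefficients, contrary to \cite{HLS02}.

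\medskip
\noindent{\em Proof of Corollary \ref{cor:wreath}}. Put $N=\bigoplus_GH$. Then $N\rtimes L$ satisfies the conjecture for every finite subgroup $L\subset G$. In the first case this is because $N\rtimes L$ is a-T-menable. In the second case $L$ is trivial, and $N$ is an increasing union of groups $H^n$. See (B1) and (B2).

By (B3), $H\wr G$ satisfies the conjecture if and only if $G$ satisfies it with coefficients in $C^*_r(N)=C^*_r(H)^{\otimes G}$. By Theorem \ref{thm:BC}(i), with $C=\C$, this holds if and only if $G$ satisfies it without coefficients. \EPf

\appendix
\section{Hilbert Modules and Equivariant $KK$-Theory}

\subsection{Hilbert modules}
Let $B$ be a separable $C^*$-algebra. For (H1)--(H3) see \cite{Bla98}, and for (H4) see \cite[3.12.14]{Ped79}.

\begin{enumerate}
\item[(H1)] $E\oplus\ell^2(B)\cong\ell^2(B)$ for every countably generated Hilbert $B$-module $E$.
\item[(H2)] Suppose that $T\in\LL(\ell^2(B))$ is unitary modulo compact operators and has index $0\in K_0(B)$. Then, for some $n$, the operator $T\oplus1$ on $\ell^2(B)^n$ is a compact perturbation of a unitary. Indeed, $K_1(\LL(\ell^2(B)))=0$, so the index map is injective, and unitaries in the identity component of a quotient algebra lift to unitaries.
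\item[(H3)] The group of path components of the unitaries in $1+\K(\ell^2(B))$ is $K_1(B)$.
\item[(H4)] Given finitely many operators in $\LL(E)$ and $\epsilon>0$, the convex hull of any tail of an approximate unit for $\K(E)$ contains an element whose commutators with these operators have norm less than $\epsilon$.
\end{enumerate}

The following is the usual Eilenberg swindle.

\begin{lem}\label{lem:swindle}
Every separable subset of $\LL(\ell^2(B))$ lies in a separable $KK$-contractible $C^*$-subalgebra.
\end{lem}

\Pf Choose isometries $s_1,s_2,\dots$ with $\sum s_is_i^*=1$ in the strict topology. Put $t=\sum s_{i+1}s_i^*$ and $\theta(T)=\sum s_iTs_i^*$. Then $s_1$ and $t$ are isometries with complementary ranges, and
$$\theta(T)=s_1Ts_1^*+t\,\theta(T)\,t^* .$$
Let $R$ be the smallest $\theta$-invariant $C^*$-subalgebra which contains $s_1$, $t$ and the given set. It is separable. In $KK(R,R)$ we have $[\theta]=1+[\theta]$, so $1=0$. \EPf

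\subsection{The category $KK^G$}
The following facts are due to Meyer and Nest \cite[Sections 2, 4 and 5]{MN06}. A {\it localizing} subcategory is a triangulated subcategory which is closed under countable direct sums. It is then closed under direct summands.

\begin{enumerate}
\item[(T1)] $KK^G$ is a triangulated category with countable direct sums. An extension with an equivariant completely positive contractive section gives an exact triangle.
\item[(T2)] Let $I$ be the closure of an increasing union of $G$-subalgebras $I_k$. Suppose there are equivariant completely positive contractions $I\to I_k$ which converge pointwise to the identity. Then $I$ is the homotopy colimit of the $I_k$.
\item[(T3)] Let $\langle\mathcal{CI}\rangle$ be the localizing subcategory generated by the algebras induced from compact subgroups. It is closed under minimal tensor product with any separable $G$-$C^*$-algebra. The full and reduced assembly maps are natural transformations of homological functors on $KK^G$, and they are isomorphisms on $\langle\mathcal{CI}\rangle$.
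\item[(T4)] A {\it Dirac morphism} is a morphism $\mathsf P\to\C$, with $\mathsf P\in\langle\mathcal{CI}\rangle$, which is invertible in $KK^L$ for every compact subgroup $L$. For any Dirac morphism, the induced map $K_*((C\otimes\mathsf P)\rtimes G)\to K_*(C\rtimes G)$ is naturally isomorphic to $\mu_C$.
\end{enumerate}

\subsection{Permanence of the Baum-Connes conjecture}
We use the following facts about the reduced conjecture for countable groups.

\begin{enumerate}
\item[(B1)] It holds for a-T-menable groups \cite{HK01}.
\item[(B2)] It passes to increasing unions of subgroups \cite{BMP03}.
\item[(B3)] Suppose that it holds for $N\rtimes L$ for every finite subgroup $L\subset G$. Then it holds for $N\rtimes G$ if and only if it holds for $G$ with coefficients in $C^*_r(N)$ \cite[Theorem 2.1]{CEO04}.
\end{enumerate}

\end{document}
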